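\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calJ}{\mathcal{J}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Enlargeable metrics and integral inequalities]{Enlargeable metrics and sharp integral inequalities for scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
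Cecchini and Schick proved that the scalar curvature of an enlargeable metric, complete or not, has no positive lower bound. We strengthen this to an integral estimate: the degree of a contracting map to the sphere is bounded by an integral over the region where the scalar curvature is small. On closed manifolds we find the sharp form of the estimate. If $n\geq 3$ and $f\colon M^n\to S^n$ is $1$-contracting, then for every $\Lambda>n(n-1)$
\[
\int_M(\Lambda-\scal)_+^{n/2}\ \geq\ \big(\Lambda-n(n-1)\big)^{n/2}\,|\deg f|\,\vol(S^n).
\]
For nonzero degree, equality holds only for isometries. The same method applies to all closed targets, and it is sharp for Einstein targets of nonnegative sectional curvature. No spin assumption and no upper bound on the dimension is needed.
\end{abstract}

\maketitle

\section{Introduction}

A manifold that is large in all directions cannot have large scalar curvature. Gromov and Lawson~\cite{GL80,GL83} expressed this principle through the notion of enlargeability. A smooth map $f$ of Riemannian manifolds is \emph{$\epsilon$-contracting} if $|df(v)|\leq\epsilon|v|$ for all tangent vectors $v$. It is \emph{compactly supported} if it is constant outside a compact set.

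\begin{definition}
A metric on a connected oriented $n$-manifold $M$ is \emph{enlargeable} if, for each $\epsilon>0$, some connected Riemannian covering $M_\epsilon$ of $M$ has a compactly supported $\epsilon$-contracting map of nonzero degree to the unit sphere $S^n$.
\end{definition}

Gromov and Lawson used the Dirac operator to show that complete enlargeable metrics on spin manifolds do not have uniformly positive scalar curvature. Cecchini and Schick removed both assumptions by means of the minimal slicings of Schoen and Yau~\cite{SY17}.

\begin{theorem}[Cecchini--Schick~\cite{CS}]\label{T:CS}
Every enlargeable metric $g$, complete or not, satisfies $\inf\scal(g)\leq0$.
\end{theorem}

Their proof shows that a compactly supported $\epsilon$-contracting map of nonzero degree to $S^n$ forces $\inf\scal(g)\leq C_n\epsilon^2$. For closed manifolds the best constant is known. It was found by Llarull~\cite{Ll} in the spin case (see also Listing~\cite{Li}), and recently by Wang, Wang, Xie and Zhu~\cite{WWXZ} in general.

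\begin{theorem}[Llarull, Wang--Wang--Xie--Zhu]\label{T:Llarull}
If $M^n$ is closed and connected and $\scal(g)\geq n(n-1)$, then every $1$-contracting map $(M,g)\to S^n$ of nonzero degree is an isometry.
\end{theorem}

Other recent extensions of Theorem~\ref{T:CS} are the weighted obstructions of Bi and Zhu~\cite{BZ} and the results on rational inessentiality and Urysohn width in~\cite{OAIa,OAIb}. Like Theorems~\ref{T:CS} and~\ref{T:Llarull}, these exclude a lower curvature bound that holds everywhere, pointwise or spectrally. In this paper we ask \emph{how much} small scalar curvature a contracting map forces, and how this amount grows with the degree. We write $x_+=\max(x,0)$. All manifolds are without boundary.

Our first result holds in the full generality of Theorem~\ref{T:CS}.

\begin{theorem}\label{T:incomplete}
Let $(M,g)$ be an oriented Riemannian $n$-manifold, complete or not, and let $f\colon M\to S^n$ be compactly supported and $\epsilon$-contracting. Then, for every $\Lambda\geq256\,n^2\epsilon^2$,
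\[
\int_M\Big(1-\frac{\scal(g)}{\Lambda}\Big)_+^{n}\,dv_g\ \geq\ \frac{|\deg f|}{(\sqrt{2n}\,\epsilon)^{n}}\,.
\]
\end{theorem}

Theorem~\ref{T:CS} uses only that this integral is nonzero. Applying the full estimate to the coverings $M_\epsilon$ gives the following.

\begin{corollary}
Let $g$ be an enlargeable metric, complete or not, and let $\Lambda>0$. Then the integral of $(\Lambda-\scal)_+^n$ over $M_\epsilon$ is at least a constant times $\epsilon^{-n}$ as $\epsilon\to0$. If the coverings can be chosen with $o(\epsilon^{-n})$ sheets, then the integral over $M$ itself is infinite. If in addition $\scal(g)$ is bounded below, then $\{\scal(g)<\Lambda\}$ has infinite volume.
\end{corollary}

Flat tori show that $o(\epsilon^{-n})$ cannot be replaced by $O(\epsilon^{-n})$.

Our main result is the sharp, scale invariant inequality for closed manifolds. The target can be any closed connected oriented Riemannian $n$-manifold $Y$. Let $c_0\geq0$ be a number such that
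\begin{equation}\label{E:c0}
\sum_{j=2}^n\sec_Y(e_1,e_j)_+\ \leq\ c_0\qquad\text{for every orthonormal basis }e_1,\dots,e_n.
\end{equation}
If $\sec_Y\leq1$, one can take $c_0=n-1$. If $Y$ is Einstein with $\sec_Y\geq0$, one can take the Einstein constant. By $|df|$ we mean the Hilbert--Schmidt norm.

\begin{theorem}\label{T:sharp}
Let $n\geq3$, let $(M,g)$ be a closed connected oriented Riemannian $n$-manifold, and let $f\colon M\to Y$ be smooth. Then, for every $c>c_0$,
\begin{equation}\label{E:sharp}
\int_M\big(c\,|df|^2-\scal(g)\big)_+^{n/2}\,dv_g\ \geq\ \big(n(c-c_0)\big)^{n/2}\,|\deg f|\,\vol(Y).
\end{equation}
If $\deg f\neq0$, equality holds if and only if $\scal_Y\equiv nc_0$ and $f$ is a Riemannian covering after a constant rescaling of $g$.
\end{theorem}

Taking $Y=S^n$ and $c=\Lambda/(n\epsilon^2)$ gives the sharp counterpart of Theorem~\ref{T:incomplete}.

\begin{corollary}\label{C:sphere}
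Let $M$ be as in Theorem~\ref{T:sharp} and let $f\colon M\to S^n$ be $\epsilon$-contracting. Then, for every $\Lambda>n(n-1)\epsilon^2$,
\[
\int_M\big(\Lambda-\scal(g)\big)_+^{n/2}\,dv_g\ \geq\ \big(\Lambda\epsilon^{-2}-n(n-1)\big)^{n/2}\,|\deg f|\,\vol(S^n).
\]
For every such $\Lambda$, the round sphere of radius $1/\epsilon$ gives equality.
\end{corollary}

\begin{remark}
Suppose $\deg f\neq0$. As $\Lambda$ decreases to $n(n-1)\epsilon^2$, Corollary~\ref{C:sphere} yields Llarull's inequality $\min\scal(g)\leq n(n-1)\epsilon^2$. As $\Lambda\to\infty$, it becomes the elementary bound $\epsilon^n\vol(M)\geq|\deg f|\vol(S^n)$. We have not found the intermediate inequalities in the literature, even for spin manifolds. The closest result we know is the integral scalar curvature bound for simplicial volume in~\cite{OAIc}. It has a dimensional constant, and it gives no information on simply connected manifolds.
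\end{remark}

\begin{remark}
For a flat torus $Y$, Theorem~\ref{T:sharp} is a sharp quantitative form of the Geroch conjecture. It is also sharp for every oriented irreducible compact symmetric space. For these targets, pointwise comparison theorems for spin maps are proved in~\cite{GS,CLTZ}.
\end{remark}

\begin{remark}
The constants in Theorem~\ref{T:incomplete} are not optimal, and we do not know whether Corollary~\ref{C:sphere} holds for incomplete metrics. We also prove nothing about maps that only contract areas.
\end{remark}

We deduce Theorem~\ref{T:sharp} from an exponential inequality. A \emph{weight} on $(M,g)$ is a smooth positive measure $m=e^{-\phi}dv_g$. Following Perelman~\cite{Pe}, put
\[
S(g,m)\ =\ \scal(g)+2\Delta\phi-|d\phi|^2.
\]

\begin{theorem}\label{T:exp}
In the situation of Theorem~\ref{T:sharp}, every weight $m$ satisfies
\[
\int_M\exp\big(c\,|df|^2-S(g,m)\big)\,dv_g\ \geq\ \big(2e(c-c_0)\big)^{n/2}\,|\deg f|\,\vol(Y).
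\]
\end{theorem}

The proof has two parts. The first is a descent along hypersurfaces in the style of Schoen and Yau~\cite{SY79}, using Gromov's $\mu$-bubbles as in his cube inequality~\cite{Gr}. At each stage we use a whole monotone family of $\mu$-bubbles. Where the family moves slowly, its leaves gain scalar curvature, and this produces an integral bound. That bound gives Theorem~\ref{T:incomplete}, and it gives Theorem~\ref{T:exp} asymptotically as $c\to\infty$. The second part is a deformation of $g$ and $f$ that raises $c$ with no loss in the inequality.

\begin{remark}
Both parts enlarge the metric by passing to a graph of prescribed mean curvature. The curvature identity for such graphs goes back to the work of Schoen and Yau on Jang's equation~\cite{SY81}. Its use for stretching a metric with the weight held fixed appears in~\cite{OAIb}. The idea of isolating the singular set of a minimizer by means of Green-type functions is due to Bi, Hao, He, Shi and Zhu, and is developed in~\cite{BW,BZ,WWXZ}. Those papers blow up the metric conformally, whereas we use a graph. The quantities in Theorem~\ref{T:exp} are suggested by the harmonic Ricci flow~\cite{Mu} and by the expander entropy~\cite{FIN}. Our proofs use only classical elliptic and regularity theory. In particular, they do not rely on Theorems~\ref{T:CS} and~\ref{T:Llarull}.
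\end{remark}

Section~\ref{S:graphs} collects the facts we need about weights and graphs. Section~\ref{S:cube} carries out the descent and proves Theorem~\ref{T:incomplete}. The deformation is constructed in Section~\ref{S:stretch}, and Theorems~\ref{T:exp} and~\ref{T:sharp} are proved in Section~\ref{S:sharp}.

\section{\bf Weighted scalar curvature and graphs}\label{S:graphs}

Here we describe how $S(g,m)$ changes under a change of weight, under passage to a hypersurface, and under a small change of metric. For $m=e^{-\phi}dv_g$ we write
\[
\Div_mZ=\Div Z-Z(\phi),\qquad\Delta_m=\Div_m\nabla,\qquad\Ric_m=\Ric+\nabla^2\phi.
\]
On vector fields, $\Div_m$ depends only on $m$.

Given smooth data near a compact subset $A$ of a manifold, we can double a compact domain around $A$ and extend the data to the double without changing them near $A$. We call this \emph{closing up} around $A$.

\subsection{Changing the weight}
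For a positive function $\psi$ and a compactly supported function $\xi$ we have
\begin{equation}\label{E:weight}
S(g,\psi^2m)=S(g,m)-4\frac{\Delta_m\psi}{\psi},\qquad
\int|d\xi|^2\,dm\ \geq\ -\int\frac{\Delta_m\psi}{\psi}\,\xi^2\,dm.
\end{equation}

\begin{lemma}\label{L:weight}
Let $(X,g)$ be a Riemannian manifold with a weight $m$.
\begin{enumerate}
\item[(a)] Let $V$ be continuous, with $\int\big(4|d\xi|^2+(S(g,m)-V)\xi^2\big)dm\geq0$ for all $\xi\in C_c^\infty(X)$. For each compact $A\subset X$ and each $\delta>0$ there is a weight $m'$ with $S(g,m')\geq V-\delta$ on $A$.
\item[(b)] If $X$ is closed and $Z$ is a smooth vector field, there is a weight $m'$ with $S(g,m')\geq S(g,m)+2\Div_mZ-|Z|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose a smooth $V'$ with $V-\delta\leq V'\leq V$, and a compact smooth domain containing $A$ in its interior. On each component of the domain take a positive first Dirichlet eigenfunction $\psi$ of $-4\Delta_m+S(g,m)-V'$. The eigenvalues are nonnegative, so we can take $m'=\psi^2m$ near $A$.

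For (b), integrate $|2\nabla\xi+\xi Z|^2\geq0$. This shows that the hypothesis of (a) holds for the smooth function $V=S(g,m)+2\Div_mZ-|Z|^2$, and we take $V'=V$.
\end{proof}

\subsection{Hypersurfaces and graphs}
Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $\mathrm{II}$ and weighted mean curvature $H_m=\Div_\Sigma\nu-\nu(\phi)$. Put $\bar m=e^{-\phi}dv_\Sigma$ and $\bar S=S(g|_\Sigma,\bar m)$. The Gauss equation gives
\[
\bar S=S(g,m)-2\Ric_m(\nu,\nu)+H_m^2-|\mathrm{II}|^2.
\]
Hence the derivative $\dot H_m$ under a variation with velocity $u\nu$ satisfies
\begin{equation}\label{E:variation}
\begin{split}
2\dot H_m&=-2\Delta_{\bar m}u-2\big(|\mathrm{II}|^2+\Ric_m(\nu,\nu)\big)u\\
&=-2\Delta_{\bar m}u+\big(\bar S-S(g,m)-|\mathrm{II}|^2-H_m^2\big)u.
\end{split}
\end{equation}

A \emph{barrier function} is a smooth odd function $T\colon\RR\to\RR$ with $1\leq T'\leq1+T^2$. Truncating the tangent function gives barrier functions with $T(\pi/2)$ as large as we please. Let $\varphi$ and $\lambda>0$ be smooth functions, let $r>0$, and put
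\begin{equation}\label{E:ht}
h_t=\lambda\,T\big((t-\varphi)/r\big),\qquad t\in\RR.
\end{equation}
Then $\partial_th_t\geq\lambda/r$. Since $2|T|\,|d\lambda|\leq\frac12\lambda^2T^2+2|d\log\lambda|^2$, we also have
\begin{equation}\label{E:barrier}
h_t^2-2|dh_t|\ \geq\ -\frac{2\lambda}{r}|d\varphi|-2|d\log\lambda|^2
\qquad\text{wherever }4|d\varphi|\leq r\lambda.
\end{equation}

\begin{lemma}\label{L:graph}
Let $(X,g)$ be closed, with a weight $m$, and let $\varphi,\lambda,r$ be as above. There are a barrier function $T$ and a smooth function $z$ with $|z-\varphi|<\pi r/2$ such that
\[
h:=\Div_mP=\lambda\,T\big((z-\varphi)/r\big),\qquad\text{where }\ P=\frac{\nabla z}{\omega},\quad\omega=\sqrt{1+|dz|^2}.
\]
The metric $g'=g+dz^2$ has inverse $g^{-1}-P\otimes P$ and volume element $\omega\,dv_g$, and
\begin{equation}\label{E:graph}
S(g',m)\ \geq\ S(g,m)+h^2+2P(h).
\end{equation}
\end{lemma}

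\begin{proof}
For any $z$, the graph of $z$ in $X\times\RR$ has induced metric $g'$ and unit normal $(P,-1/\omega)$. Its weighted mean curvature is $h=\Div_mP$, and $\bar m=\omega m$. Its downward translates have normal speed $u=1/\omega$, and $\dot H_m=uP(h)$ for the corresponding normal variation. By~\eqref{E:weight} and~\eqref{E:variation},
\begin{align*}
S(g',m)&=\bar S-2\frac{\Delta_{\bar m}u}{u}+|d\log u|_{g'}^2\\
&=S(g,m)+h^2+2P(h)+|\mathrm{II}|^2+|d\log u|_{g'}^2.
\end{align*}
This proves~\eqref{E:graph}.

To solve the equation, replace $\varphi$ by $s\varphi$ with $s\in[0,1]$. For $s=0$ the solution is $z=0$. At an extremum of $z-s\varphi$, comparison with $s\varphi$ bounds $h$, on the relevant side, by a constant independent of $s$ and $T$. So $|z-s\varphi|<\pi r/2$ if $T(\pi/2)$ is large enough. Fix such a $T$.

At a minimum of $u$, the first line of~\eqref{E:variation} gives $P(h)\leq C$. On the other hand, $P(z)=\omega-\omega^{-1}$, so the equation gives $P(h)\geq(\lambda/r)(\omega-\omega^{-1})-C$. This bounds $|dz|$ uniformly in $s$. The De Giorgi--Nash and Schauder estimates~\cite{GT} then bound all derivatives. The linearization is invertible by the maximum principle, since $T'>0$. So the continuity method reaches $s=1$.
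\end{proof}

We shall use the inequality $\omega-\omega^{-1}\geq2\log\omega$ to pay for the increase of volume.

\subsection{Small changes of the metric}
For a symmetric contravariant $2$-tensor $K$ put $\calL K=\Div_m\Div_mK-\langle K,\Ric_m\rangle$.

\begin{lemma}\label{L:perturb}
If $(g')^{-1}=g^{-1}-K$ with $|K|\leq\frac12$, then
\[
\big|S(g',m)-S(g,m)-\calL K\big|\ \leq\ C_n|\nabla K|^2.
\]
Moreover, for a function $\mu$ and a vector field $P$ with $h=\Div_mP$,
\begin{multline*}
\calL(\mu P\otimes P)=\mu\big(h^2+2P(h)+\tr(\nabla P\circ\nabla P)\big)\\
+d\mu(hP+\nabla_PP)+\Div_m\big(P(\mu)P\big).
\end{multline*}
\end{lemma}

\begin{proof}
Put $G=(g')^{-1}$ and $dv_{g'}=e^\psi dv_g$. Write $\equiv$ for equality up to terms bounded by $C_n|\nabla K|^2$. We have $\Delta_{g'}u=\Div(G\,du)+G(d\psi,du)$. The difference $\Gamma$ of the Levi-Civita connections therefore satisfies
\[
\Gamma^k_{ki}=\nabla_i\psi,\qquad G^{ij}\Gamma_{ij}^k=-\nabla_iG^{ik}-G^{ik}\nabla_i\psi.
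\]
Since $\Ric(g')_{ij}\equiv\Ric_{ij}+\nabla_k\Gamma^k_{ij}-\nabla_i\nabla_j\psi$, we obtain
\begin{align*}
\scal(g')&\equiv\langle G,\Ric\rangle-\Div\Div G-2\Div(G\,d\psi),\\
2\Delta_{g'}(\phi+\psi)-|d(\phi+\psi)|^2_{g'}&\equiv2\Div(G\,d\psi)+2\Div(G\,d\phi)-G(d\phi,d\phi).
\end{align*}
Adding these gives $S(g',m)\equiv-\calL G=S(g,m)+\calL K$.

The second formula follows from the Leibniz rule and the Ricci identity
\[
\Div_m\nabla_PP=\tr(\nabla P\circ\nabla P)+P(h)+\Ric_m(P,P).\qedhere
\]
\end{proof}

\section{\bf An integral inequality for maps to a cube}\label{S:cube}

In this section we prove Theorem~\ref{T:incomplete} in a local form that is suited to induction on the dimension. Let $Q^k=(-1,1)^k$, and fix $0<r<\frac12$ and $\lambda_0>0$.

\begin{theorem}\label{T:cube}
Let $(X,g)$ be an oriented Riemannian $k$-manifold with a weight $m$. Let $F\colon X\to\RR^k$ be smooth, with $F^{-1}(\overline{Q^k})$ compact, and let $d$ be its degree over $Q^k$. Let $\lambda\geq\lambda_0$ be a smooth function with $4|dF^i|\leq r\lambda$ for all $i$. Put
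\[
W=\frac{2\lambda}{r}\sum_{i=1}^k|dF^i|+2k\,|d\log\lambda|^2-S(g,m).
\]
Then
\[
\int_{F^{-1}(Q^k)}\Big(\frac{r\,W_+}{2k\lambda_0}\Big)^k\,dv_g\ \geq\ (2-4r)^k\,|d|.
\]
\end{theorem}

\subsection{A neck around the singular set}
The stability inequality for a hypersurface has the coefficient $2$ in front of $|d\xi|^2$, while Lemma~\ref{L:weight} allows $4$. We spend the difference on moving the singular set far away.

\begin{lemma}\label{L:neck}
Let $\Sigma$ be a smooth hypersurface of dimension $\ell\geq7$ and bounded mean curvature in a closed weighted Riemannian manifold. Suppose that $\calS=\overline\Sigma\setminus\Sigma$ is compact and has zero $(\ell-5)$-dimensional Hausdorff measure. Let $V$ be continuous on $\Sigma$, with
\begin{equation}\label{E:stable}
\int_\Sigma\big(2|d\xi|^2+(\bar S-V)\xi^2\big)\,d\bar m\ \geq\ 0\qquad\text{for all }\xi\in C_c^\infty(\Sigma).
\end{equation}
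Let $K\geq2$, let $0<\delta<1$, and let $U$ be a neighborhood of $\calS$. Then there are an open set $\Sigma'\subset\Sigma$, a smooth function $z$ on $\Sigma'$ and a weight $m'$ on $\Sigma'$ such that, with $g'=g|_\Sigma+dz^2$ and $\omega=\sqrt{1+|dz|^2}$,
\begin{enumerate}
\item[(a)] $\{z\leq K\}$ is compact, and $\Sigma\setminus U\subset\{z<2\}$;
\item[(b)] $S(g',m')\geq V-\delta+K\log\omega$ on $\Sigma'$;
\item[(c)] $S(g',m')\geq V+K$ on $\{z\geq2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed the ambient manifold isometrically in a Euclidean space. Let $\rho$ be the Euclidean distance to a point of $\calS$. On $\Sigma$ we have $|d\rho|\leq1$ and $|\Delta_{\bar m}\rho^2-2\ell|\leq C\rho$. Hence, for $2\leq q\leq\ell-3$,
\begin{equation}\label{E:kernel}
-\Delta_{\bar m}\rho^{-q}\ \geq\ q\,(\ell-q-2-C\rho)\,\rho^{-q-2}\ \geq\ \rho^{-q-2}-C.
\end{equation}
The constants do not depend on the point of $\calS$.

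Put $p=\ell-5$ and $\gamma=\delta/(8pK^2)$. Cover $\calS$ by finitely many open balls with centers $x_i\in\calS$ and radii $r_i$, and put $a_i=e^{(K+3)/\gamma}r_i^p$. We can make $\alpha=\sum a_i$ as small as we wish. With $\rho_i=|x-x_i|$, define on $\Sigma$
\begin{gather*}
G=1+\sum a_i\rho_i^{-p},\qquad D=\frac1G\sum a_i\rho_i^{-p-2},\\
\mu=\sqrt{K^2+D},\qquad\psi=\gamma\log G.
\end{gather*}
Put also $G_2=\mu^2G=K^2G+\sum a_i\rho_i^{-p-2}$ and $\Psi=\sqrt{GG_2}$. By~\eqref{E:kernel} with $q=p$ and $q=p+2$,
\[
-2\frac{\Delta_{\bar m}\Psi}{\Psi}=-\frac{\Delta_{\bar m}G}{G}-\frac{\Delta_{\bar m}G_2}{G_2}+2|d\log\mu|^2\ \geq\ D+2|d\log\mu|^2-C\alpha.
\]
We have $\psi>K+3$ on the covering balls, so $A=\{\psi\leq K+3\}$ is a compact subset of $\Sigma$. Add to~\eqref{E:stable} twice the inequality in~\eqref{E:weight} for $\Psi$. For small $\alpha$, Lemma~\ref{L:weight} then gives a weight $m'$ with
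\[
S(g|_\Sigma,m')\ \geq\ V+D+2|d\log\mu|^2-\delta/2\qquad\text{on }A.
\]
The Cauchy--Schwarz inequality gives $|d\psi|\leq\gamma p\sqrt D$. Thus $4|d\psi|\leq\mu$ and $2\mu|d\psi|\leq(\delta+D)/2$.

Close up around $A$, and apply Lemma~\ref{L:graph} to the weight $m'$ with $(\varphi,\lambda,r)=(\psi,\mu,1)$. Restrict the solution $z$ to $\Sigma'=\{\psi<K+3\}$. Since $|z-\psi|<\pi/2$, the set $\{z\leq K\}$ is compact. By~\eqref{E:graph} and~\eqref{E:barrier},
\[
S(g',m')\ \geq\ V+\tfrac12D-\delta+2\mu(\omega-\omega^{-1}).
\]
This implies (b).

Finally, choose $\rho_*>0$ so that $U$ contains the $\rho_*$-neighborhood of $\calS$ and $\rho_*^{-2}\geq8(K+1)$. Take $\alpha\leq\rho_*^p/2$. At a point where $G\geq2$, the terms with $\rho_i<\rho_*$ contribute at least $G-\frac32\geq G/4$ to $G$. Such a point therefore lies in $U$ and has $D\geq\rho_*^{-2}/4$. A point where $G<2$ lies in $\Sigma'$ and has $z<2$. This proves (c) and the rest of (a).
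\end{proof}

\subsection{Proof of Theorem~\ref{T:cube}}
We argue by induction on $k$. Close up around $F^{-1}(\overline{Q^k})$, choosing the extension of $\lambda$ so large that $\lambda\geq\lambda_0$ and $4|dF^i|\leq r\lambda$ still hold. From now on $X$ denotes the closed manifold, and $X_0\subset X$ is an open neighborhood of the original compact set on which nothing was changed. Put $O=X_0\cap F^{-1}(Q^k)$, $\varphi=F^k$ and $F'=(F^1,\dots,F^{k-1})$.

\smallskip
\emph{Step 1. A monotone family of $\mu$-bubbles.}
For $t\in I=(-1+2r,1-2r)$ let $h_t$ be as in~\eqref{E:ht}. Choose a set $\Omega_t$ that minimizes
\[
\int_{\partial^*\Omega}e^{-\phi}\,d\mathcal H^{k-1}-\int_\Omega h_t\,dm
\]
among sets of finite perimeter. We use the following standard facts; see~\cite{Ma,Si}.
\begin{itemize}
\item Minimizers exist. The boundary $\partial\Omega_t$ is the disjoint union of a smooth hypersurface $\Sigma_t$ of finite area and a compact set $\calS_t\subset\overline{\Sigma_t}$ of Hausdorff dimension at most $k-8$. The latter is empty if $k\leq7$.
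\item For the outer normal, $H_m=h_t$ on $\Sigma_t$.
\item If $s\to t$ and $\Omega_s\to\Omega_t$ in $L^1$, then near any compact part of $\Sigma_t$ the sets $\partial\Omega_s$ are normal graphs of functions that tend smoothly to zero.
\end{itemize}
Comparison with $\Omega_s\cap\Omega_t$ and $\Omega_s\cup\Omega_t$ shows that $\Omega_s\subset\Omega_t$ for $s<t$, because $h_s<h_t$.

If $B$ is a geodesic ball of small radius $\rho$, the divergence theorem for its radial vector field shows that adding $B$ to a set $\Omega$ increases the weighted perimeter by at most $C\rho^{-1}m(B\setminus\Omega)$. So $B\subset\Omega_t$ whenever $h_t>C/\rho$ on $B$. The same argument applies to the complement of $\Omega_t$. Since $2>\pi/2$, we can therefore choose $T(\pi/2)$ so large that, for all $t\in I$,
\begin{equation}\label{E:between}
\{\varphi\leq t-2r\}\subset\operatorname{int}\Omega_t,\qquad\overline{\Omega_t}\subset\{\varphi<t+2r\}.
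\end{equation}

Almost every $y\in Q^{k-1}$ lies outside $F'(\calS_t)$ and is a regular value of $F'$ on both $X$ and $\Sigma_t$. For such $y$, the curve $X_0\cap F'^{-1}(y)$ meets $\{|\varphi|\leq1\}$ in a compact set, and it crosses this band $\pm d$ times, counted with signs. By~\eqref{E:between},
\begin{equation}\label{E:degree}
\text{the signed number of points of }\Sigma_t\cap X_0\cap F'^{-1}(y)\text{ is }\pm d.
\end{equation}

\smallskip
\emph{Step 2. The speed of the family.}
Let $\zeta$ be equal to $(rW_+/2k\lambda_0)^k$ on $O$ and to zero elsewhere. It is bounded and lower semicontinuous. The functions $\vol(\Omega_t)$ and $a(t)=\int_{\Omega_t}\zeta\,dv_g$ are nondecreasing, hence differentiable almost everywhere. Fix a point $t$ where both are differentiable, and write $\Sigma=\Sigma_t$ and $\calS=\calS_t$. It suffices to prove
\begin{equation}\label{E:goal}
a'(t)\ \geq\ (2-4r)^{k-1}|d|,
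\end{equation}
since the theorem then follows by integration over $I$.

As $s\downarrow t$, write $\partial\Omega_s$ locally as the normal graph of a function $u_s\geq0$ over $\Sigma$. The quotients $u_s/(s-t)$ are bounded in $L^1_{\rm loc}$, because the volume is differentiable at $t$. Subtracting the two mean curvature equations shows that the quotients solve linear elliptic equations whose coefficients and right-hand sides converge smoothly. By interior estimates, a subsequence converges smoothly on compact sets to a function $u\geq0$ on $\Sigma$. For the velocity $u\nu$ we then have
\[
\dot H_m=u\,\nu(h_t)+\partial_th_t.
\]
By~\eqref{E:variation} and $\partial_th_t>0$, the function $u$ has no zeros. Fatou's lemma gives
\begin{equation}\label{E:Fatou}
a'(t)\ \geq\ \int_\Sigma\zeta\,u\,dv_\Sigma.
\end{equation}

Define on $\Sigma$, using the norms of $X$,
\[
W'=W-\frac{2\lambda_0}{ru},\qquad\Pi=\frac{2\lambda}{r}\sum_{i<k}|dF^i|+2(k-1)|d\log\lambda|^2.
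\]
By~\eqref{E:variation} and~\eqref{E:barrier},
\begin{equation}\label{E:slice}
\bar S-2\frac{\Delta_{\bar m}u}{u}\ \geq\ S(g,m)+h_t^2+2\nu(h_t)+\frac{2\lambda_0}{ru}\ \geq\ \Pi-W'.
\end{equation}

If $k=1$, then $\Sigma$ is a finite set and~\eqref{E:slice} says that $W'\geq0$. So $\zeta u\geq1$ on $\Sigma\cap O$, and~\eqref{E:goal} follows from~\eqref{E:degree} and~\eqref{E:Fatou}.

Now let $\ell=k-1\geq1$. The arithmetic--geometric mean inequality gives
\[
\frac1u\Big(\frac{(x-1/u)_+}{\ell}\Big)^\ell\ \leq\ \Big(\frac{x_+}{k}\Big)^k\qquad\text{for all }x\in\RR.
\]
Taking $x=rW/2\lambda_0$ and using~\eqref{E:Fatou}, we reduce~\eqref{E:goal} to
\begin{equation}\label{E:induct}
\int_{\Sigma\cap O}\Big(\frac{r\,W'_+}{2\ell\lambda_0}\Big)^\ell\,dv_\Sigma\ \geq\ (2-4r)^\ell|d|.
\end{equation}

\smallskip
\emph{Step 3. Applying the induction hypothesis.}
By~\eqref{E:weight} and~\eqref{E:slice}, inequality~\eqref{E:stable} holds with $V=\Pi-W'$. Let $0<\delta<1$. If $\calS$ is empty, Lemma~\ref{L:weight} gives a weight $m'$ on $\Sigma$ with $S(g|_\Sigma,m')\geq V-\delta$. We apply the induction hypothesis to $F'$ on $\Sigma\cap X_0$ and let $\delta\to0$. This gives~\eqref{E:induct}.

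Suppose that $\calS$ is not empty, so that $\ell\geq7$. Fix $y$ as in~\eqref{E:degree}. Choose a neighborhood $U$ of $\calS$ and a number $b>1$ such that $y+b(F'-y)\notin\overline{Q^\ell}$ on $U$. Choose a smooth function $\chi\colon\RR\to[0,\log b]$ with $0\leq\chi'\leq\delta$ that vanishes on $(-\infty,2]$ and equals $\log b$ on some interval $[K_0,\infty)$. Apply Lemma~\ref{L:neck} with a large $K\geq K_0$. On $\Sigma'\cap X_0$ put
\[
\widetilde F=y+e^{\chi(z)}(F'-y),\qquad\widetilde\lambda=(1+C_1\delta)\,e^{\chi(z)}\lambda.
\]
The constants $C_1$ and $C$ in the rest of the proof are independent of $\delta$ and $K$. Since $|dz|_{g'}\leq1$, a suitable $C_1$ ensures that $4|d\widetilde F^i|_{g'}\leq r\widetilde\lambda$.

The cube is convex. Hence $\widetilde F^{-1}(Q^\ell)\subset O$, and $\widetilde F^{-1}(\overline{Q^\ell})$ is a closed subset of the compact set $\{z\leq K\}\cap X_0\cap F^{-1}(\overline{Q^k})$. The maps $\widetilde F$ and $F'$ have the same preimage of $y$ and agree near it. So $\widetilde F$ has degree $\pm d$ over $Q^\ell$.

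Let $\widetilde W$ be the function that Theorem~\ref{T:cube} associates with $(g',m',\widetilde F,\widetilde\lambda)$. Note that $W'\leq\max W$. For large $K$, Lemma~\ref{L:neck} gives
\[
\widetilde W\leq C-K\leq0\ \text{ on }\{z\geq2\},\qquad
\widetilde W\leq W'+C\delta-K\log\omega\ \text{ on }\{z\leq2\}.
\]
For $x\leq K$ we have $(x-K\log\omega)_+\leq x_+/\omega$. Thus, for large $K$,
\[
\widetilde W_+^\ell\,dv_{g'}\ \leq\ (W'+C\delta)_+^\ell\,dv_\Sigma.
\]
The induction hypothesis now yields~\eqref{E:induct} with $W'+C\delta$ in place of $W'$. Since $\Sigma$ has finite area and $W'$ is bounded above, we may let $\delta\to0$.
\hfill$\square$

\subsection{Proof of Theorem~\ref{T:incomplete}}
We may assume that $f$ equals the south pole outside a compact set. Let $X$ be the preimage of the open northern hemisphere. Let $F$ be $\sqrt{2n}$ times the orthogonal projection of $f$ to the equatorial plane. Then $F^{-1}(\overline{Q^n})$ is compact, $|d|=|\deg f|$, and $|dF^i|\leq\sqrt{2n}\,\epsilon$. Take
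\[
m=dv_g,\qquad r=\tfrac14,\qquad\lambda=\lambda_0=\frac{\Lambda}{8n\sqrt{2n}\,\epsilon}.
\]
The assumption on $\Lambda$ gives $4|dF^i|\leq r\lambda$, and we have $W\leq\Lambda-\scal(g)$. Theorem~\ref{T:cube} now gives the claim.
\hfill$\square$

\section{\bf A stretching construction}\label{S:stretch}

We now show how to raise the coefficient $c$ in Theorem~\ref{T:exp}. The model is the flow in which $\partial_tg=c\,f^*g_Y$ and $\partial_tc=c/2$, while $f$ follows the weighted harmonic map heat flow. Instead of solving this system, we construct a discrete step whose length does not depend on the geometry of $M$.

Embed $Y$ isometrically in $\RR^N$, with nearest point projection $\pi$. Let $B$ be the second fundamental form, extended to vectors of $\RR^N$ by tangential projection. For a linear map $p\colon\RR^n\to T_yY$ put $B_p=B(p\,\cdot,p\,\cdot)$. Let $x_i$ be the eigenvalues of $p^Tp$, and let $e_i$ be the corresponding singular directions in $T_yY$. The Gauss equation and~\eqref{E:c0} give
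\begin{equation}\label{E:Gauss}
|\tr B_p|^2-|B_p|^2=\sum_{i\neq j}\sec_Y(e_i,e_j)\,x_ix_j\ \leq\ c_0\,|p^Tp|^2.
\end{equation}

Fix $c_1>c_0$ and put $x_*=4n/(c_1-c_0)$. In this section $C$ denotes constants that depend only on $Y\subset\RR^N$, $c_0$ and $c_1$. Let $\eta>0$ be small in terms of these data. Choose a smooth nondecreasing function $b\colon[0,\infty)\to[1,\eta^{-4}]$ and a number $L\geq1$ such that
\begin{equation}\label{E:b}
b=1\text{ on }[0,3x_*],\qquad b=\eta^{-4}\text{ on }[L^2/4,\infty),\qquad s\,b'(s)\leq\eta\,b(s).
\end{equation}
The growth of $b$ serves only to keep the Lipschitz constant under control. Put $E(s)=\int_0^sb$ and
\[
\calZ_c(g,m,f)=\int_M\exp\big(c\,E(|df|_g^2)-S(g,m)\big)\,dv_g.
\]

\begin{proposition}\label{P:step}
For every $c^*\geq c_1$ there is $\tau_0>0$ with the following property. Let $0<\tau<\tau_0$ and $c\in[c_1,c^*]$. Let $(M^n,g)$ be closed, with a weight $m$ and an $L$-contracting map $f\colon M\to Y$. Then there are a metric $g'$, a weight $m'$ and an $L$-contracting map $f'\colon(M,g')\to Y$ homotopic to $f$ such that
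\[
\log\frac{\calZ_{(1+\tau/2)c}(g',m',f')}{\calZ_c(g,m,f)}\ \leq\ \tau\Big(\frac{nc}{4(c-c_0)}+\frac{C\eta}{c}+\frac{C}{L^2}\Big).
\]
\end{proposition}

\begin{proof}
Put
\[
\bar\mu=c\,\eta^{-4},\qquad\sigma=\frac{2}{\bar\mu L^2},\qquad\theta=\frac\tau\sigma.
\]
Then $c\sigma L^2=2\eta^4$, so $\sigma L^2\leq C\eta^4$ and $\tau\leq\theta$. The number $\tau_0$ and the constants implicit in $O(\cdot)$ may depend on $\eta,b,L,c^*$ in addition to the data above. They never depend on $(M,g,m,f)$. Norms and derivatives refer to $g$ unless indicated otherwise.

\smallskip
\emph{Step 1. The new metric and the new map.}
Put $g_0=g$. For $a=1,\dots,N$ in turn, apply Lemma~\ref{L:graph} to $(g_{a-1},m)$ with
\[
\varphi=\sqrt{\tau\bar\mu}\,f^a,\qquad r=\sqrt{\tau\bar\mu}\,\eta,\qquad\lambda=r/\sigma.
\]
Write the solution as $\sqrt{\tau\bar\mu}\,u^a$, and put
\begin{gather*}
g_a=g_{a-1}+\tau\bar\mu\,(du^a)^2,\qquad s_a=|du^a|_{g_{a-1}},\\
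\omega_a=\sqrt{1+\tau\bar\mu s_a^2},\qquad P_a=\omega_a^{-1}\nabla^{g_{a-1}}u^a.
\end{gather*}
Let $w=u-f\colon M\to\RR^N$. Then $h^a:=\Div_mP_a=(\eta/\sigma)\,T_a(w^a/\eta)$ for barrier functions $T_a$. Consequently
\begin{equation}\label{E:w}
|w|\leq C\eta,\qquad|w|\leq\sigma|h|.
\end{equation}
We have $P_a(w^a)\geq(s_a^2-Ls_a)/\omega_a$ and $1\leq T_a'\leq1+(\sigma h^a/\eta)^2$. Hence
\begin{equation}\label{E:Ph}
2P_a(w^a)\geq\frac{s_a^2}{\omega_a}-L^2,\qquad
2P_a(h^a)\geq\frac2\sigma P_a(w^a)-C\eta\,(h^a)^2.
\end{equation}

Write $p=df$ and $q=du$, and put $\mu=c\,b(|q|^2)$ and $\mu_f=c\,b(|p|^2)$. Define
\[
(g')^{-1}=g^{-1}-\tau\mu\sum_aP_a\otimes P_a,\qquad f'=\pi(f+\theta w).
\]
Since $g_N^{-1}=g^{-1}-\tau\bar\mu\sum P_a\otimes P_a$, the tensor $g'$ is a metric with $g\leq g'\leq g_N$. Where $|q|\geq L/2$, we have $g'=g_N=g+\tau\bar\mu\,q^Tq$. For small $\tau$ the map $f'$ is defined and homotopic to $f$.

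The differential of $\pi$ at $f+\theta w$ has operator norm at most $1+C\theta\eta$, and $d(f+\theta w)=(1-\theta)p+\theta q$. By convexity,
\[
f'^*g_Y\leq(1+C\theta\eta)^2\big((1-\theta)p^Tp+\theta q^Tq\big)\leq\Big(1-\frac\theta2\Big)L^2g+2\theta\,q^Tq.
\]
Where $|q|\leq L/2$, this is at most $L^2g$. Elsewhere it is at most $L^2g'$, because $2\theta=\tau\bar\mu L^2$. So $f'$ is $L$-contracting.

\smallskip
\emph{Step 2. The new weight.}
Fix a smooth function $\kappa\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,3n]$ and $0$ on $[4n,\infty)$. Put $\chi=\mu\,\kappa(|q|^2/L^2)$. Let $B_{ab}$ be the value of $B$ on the $a$-th and $b$-th standard basis vectors of $\RR^N$; it is a normal field along $Y$. Define
\[
Z_1=\sum_aP_a(\mu)P_a,\qquad Z_2=\chi\sum_{a,b}\big\langle B_{ab}\circ f,\ q(\nabla u^b)\big\rangle P_a,
\]
and $Z=-\frac\tau2Z_1-\tau Z_2$. By Lemma~\ref{L:weight}(b) there is a weight $m'$ with
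\[
S(g',m')\ \geq\ S(g',m)+2\Div_mZ-|Z|_{g'}^2.
\]
The logarithm of the ratio of the two densities in the proposition is
\[
\calJ=\Big(1+\frac\tau2\Big)cE(|df'|^2_{g'})-cE(|p|^2)-S(g',m')+S(g,m)+\log\frac{dv_{g'}}{dv_g}.
\]
We bound $\calJ$ at each point.

\smallskip
\emph{Step 3. Points where $|q|$ is large.}
Suppose that $|q|^2>4nL^2$. Then $g'=g_N$ and $Z=0$ near the point. By~\eqref{E:graph} and~\eqref{E:Ph},
\[
S(g',m')-S(g,m)\ \geq\ \theta\bar\mu\Big(\sum_a\frac{s_a^2}{\omega_a}-NL^2\Big).
\]
Moreover,
\[
\log\frac{dv_{g'}}{dv_g}=\sum_a\log\omega_a\leq\frac{\tau\bar\mu}{2}\sum_a\frac{s_a^2}{\omega_a},\qquad
\frac{s_a^2}{\omega_a}\geq|du^a|_{g_a}^2\geq|du^a|^2_{g'}.
\]
The function $cE$ is increasing and $\bar\mu$-Lipschitz, and $|df'-p|_{g'}\leq C\theta(L+|q|_{g'})$. Therefore
\[
\calJ\ \leq\ \theta\bar\mu\Big(-\tfrac12|q|_{g'}^2+C\theta|q|_{g'}^2+CL|q|_{g'}+CL^2\Big).
\]
Finally, $|q|_{g'}^2\geq|q|^2/(1+\tau\bar\mu|q|^2)$. So there is $R=CL$ such that, for small $\tau$, we have $\calJ\leq0$ wherever $|q|\geq R$.

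\smallskip
\emph{Step 4. Expansion where $|q|\leq R$.}
The field $P_a$ is a universal smooth function of $q$ and $\tau\bar\mu$, and it equals $\nabla u^a$ for $\tau=0$. Hence
\[
P_a=\nabla u^a+O(\tau),\qquad\nabla P_a=\nabla^2u^a+O(\tau)|\nabla^2u|.
\]
Also $|P_a|\leq|q|$. By~\eqref{E:b}, we have $|q||d\mu|\leq2\eta\mu|\nabla^2u|$ and $|q||d\chi|\leq C\mu|\nabla^2u|$. Put $A=|\nabla^2u|^2+|h|^2$. Lemma~\ref{L:perturb} and~\eqref{E:Ph} give
\begin{equation}\label{E:dS}
\frac{S(g',m)-S(g,m)}{\tau}\geq(1-C\eta)\mu A+\frac{2\mu}{\sigma}\langle q,dw\rangle+\Div_mZ_1-O(\tau)(1+A).
\end{equation}
The derivative of $\pi(f+\theta w)$ at $\theta=0$ is the tangential part $w^\top$ of $w$, and $\langle p,dw^\top\rangle=\langle p,dw\rangle+\langle w,\tr B_p\rangle$. Therefore
\begin{equation}\label{E:dE}
\frac{|df'|^2_{g'}-|p|^2}{\tau}=-\mu\langle p^Tp,q^Tq\rangle+\frac2\sigma\big(\langle p,dw\rangle+\langle w,\tr B_p\rangle\big)+O(\tau).
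\end{equation}
We also have $\log(dv_{g'}/dv_g)=\frac\tau2\mu|q|^2+O(\tau^2)$ and $|Z|^2_{g'}=O(\tau^2)(1+A)$.

Next we expand $\Div_mZ_2$. On the support of $\chi$ we have $|q|\leq CL$. Since $B_{ab}$ is normal to $Y$, we have $\langle B_{ab},q(\cdot)\rangle=\langle B_{ab},dw(\cdot)\rangle$. The terms in which $\chi$, $P_a$ or $\nabla u^b$ is differentiated are thus bounded by $C\mu L|dw|\sqrt A$. Up to $O(\tau)(1+A)$, the two remaining terms are, in an orthonormal frame,
\[
\chi\sum_{i,j}\big\langle B(q_i,q_j),\nabla^2_{ij}u\big\rangle+\chi\sum_{i,j,a,b}q_i^aq_j^b\,\big\langle\partial_{p_i}B_{ab},q_j\big\rangle.
\]
Replace $q$ by $p$ here, and use $\langle\partial_{p_i}B_{ab},p_j\rangle=-\langle B_{ab},B(p_i,p_j)\rangle$. The error is at most $C\mu L|dw|(\sqrt A+|p|^2+L|dw|)$. By Young's inequality and $\sigma L^2\leq C\eta^4$,
\begin{multline}\label{E:dZ}
\big|\Div_mZ_2-\chi\langle\nabla^2u-B_p,B_p\rangle\big|\\
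\leq\ \eta\mu\Big(A+|p|^4+\frac{|dw|^2}{\sigma}\Big)+O(\tau)(1+A).
\end{multline}

We combine~\eqref{E:dS}, \eqref{E:dE} and~\eqref{E:dZ} with three elementary inequalities, which follow from the monotonicity of $b$ and from $0\leq\chi\leq\mu$:
\begin{gather*}
cE(|p|^2)\leq\mu_f|p|^2,\qquad2\langle\mu q-\mu_fp,\,q-p\rangle\geq(\mu+\mu_f)|dw|^2,\\
(1-C\eta)\mu|\nabla^2u|^2-2\chi\langle\nabla^2u-B_p,B_p\rangle\geq\chi|B_p|^2-C\eta\mu|p|^4.
\end{gather*}
For small $\tau$, the terms $O(\tau)A$ are at most $\eta\mu A$. We obtain
\begin{equation}\label{E:J}
\begin{split}
\frac{\calJ}{\tau}\ \leq\ &\frac{\mu|q|^2+\mu_f|p|^2}{2}-\frac{\mu+\mu_f}{2\sigma}|dw|^2-\mu\mu_f\langle p^Tp,q^Tq\rangle-\chi|B_p|^2\\
&-(1-C\eta)\mu|h|^2+\frac{2\mu_f}{\sigma}\langle w,\tr B_p\rangle+C\eta\mu|p|^4+O(\tau).
\end{split}
\end{equation}

\smallskip
\emph{Step 5. Conclusion where $|q|\leq R$.}
Note that $\langle p^Tp,q^Tq\rangle\geq0$. Suppose first that $|dw|\geq|p|/2$. By~\eqref{E:w}, the positive terms in~\eqref{E:J} are at most $C(\mu+\mu_f)(L^2+\eta/\sigma)|dw|^2+O(\tau)$. For small $\eta$ it follows that $\calJ/\tau\leq O(\tau)$.

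Now suppose that $|dw|<|p|/2$, and put $x=|p|^2\leq nL^2$. Then $x/4\leq|q|^2\leq3x$. Hence $\chi=\mu$, and $|\mu_f-\mu|\leq C\eta\mu$ by~\eqref{E:b}. Since $|w|\leq\sigma|h|$, the second line of~\eqref{E:J} is at most
\[
\mu|\tr B_p|^2+C\eta\mu x^2+O(\tau).
\]
Using $\mu_f\geq c$, we also have
\begin{align*}
\tfrac12|q|^2&\leq\tfrac12x+\frac{|dw|^2}{4\sigma}+C\sigma x,\\
-\mu_f\langle p^Tp,q^Tq\rangle&\leq-c\,|p^Tp|^2+\frac{|dw|^2}{4\sigma}+C\sigma c^2x^3.
\end{align*}
Insert these into~\eqref{E:J}, and use~\eqref{E:Gauss}, $|p^Tp|^2\geq x^2/n$ and $c\sigma=2\eta^4/L^2$. This gives
\begin{equation}\label{E:final}
\frac\calJ\tau\leq\Big(\frac{\mu+\mu_f}{2}+C\sigma\mu\Big)x-\mu\Big(\frac{c-c_0}{n}-C\eta-\frac{C\eta^4c\,x}{L^2}\Big)x^2+O(\tau).
\end{equation}
We have $1+c\leq C(c-c_0)$. So, for small $\eta$, the first bracket is at most $2\mu$ and the second is at least $(c-c_0)/2n$. If $x\geq x_*$, it follows that $\calJ/\tau\leq O(\tau)$.

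If $x\leq x_*$, then $\mu=\mu_f=c$. Replace $x$ by $x_*$ inside the second bracket of~\eqref{E:final}, and maximize the resulting quadratic polynomial in $x$. We get
\[
\frac\calJ\tau\ \leq\ \frac{nc}{4(c-c_0)}+\frac{C\eta}{c}+\frac{C}{L^2}+O(\tau).
\]
For small $\tau_0$ the terms $O(\tau)$ are at most $L^{-2}$. The required bound for $\calJ$ therefore holds on all of $M$.
\end{proof}

\section{\bf The sharp inequality}\label{S:sharp}

It remains to combine the two preceding sections. We first check that Theorem~\ref{T:cube} gives the right constant when $c$ is large.

\begin{lemma}\label{L:large}
For $0<\delta<\frac12$ there is a constant $C_\delta$, depending only on $\delta$ and $Y$, with the following property. If $(M^n,g)$ is closed and oriented, $f\colon M\to Y$ is $L$-contracting and $c\geq C_\delta L^2$, then every weight $m$ satisfies
\[
\int_M\exp\big(c|df|^2-S(g,m)\big)\,dv_g\ \geq\ (1-2\delta)^{n+1}(2ec)^{n/2}\,|\deg f|\,\vol(Y).
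\]
\end{lemma}

\begin{proof}
By the Vitali covering theorem there are finitely many $1$-contracting charts $y_j\colon U_j\to\RR^n$ of $Y$ and numbers $a_j>0$ with the following properties. The image of $y_j$ contains $[-a_j,a_j]^n$, the preimages $Q_j$ of the open cubes are disjoint, and $\sum(2a_j)^n\geq(1-2\delta)\vol(Y)$.

Apply Theorem~\ref{T:cube} on $f^{-1}(U_j)$ with
\[
F=a_j^{-1}\,y_j\circ f,\qquad r=\delta,\qquad\lambda=\lambda_0=\delta a_j\sqrt{c/2}.
\]
The condition $4|dF^i|\leq r\lambda$ holds if $c\geq32L^2/(\delta a_j)^4$. We have
\[
W\ \leq\ \sqrt{2nc}\,|df|-S(g,m)\ \leq\ c|df|^2+\frac n2-S(g,m).
\]
Since $(W_+/n)^n\leq e^{W-n}$, the theorem gives
\[
e^{-n/2}\int_{f^{-1}(Q_j)}e^{c|df|^2-S(g,m)}\,dv_g\ \geq\ (2c)^{n/2}(1-2\delta)^n(2a_j)^n\,|\deg f|.
\]
Now sum over $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:exp}}
We may assume that $\deg f\neq0$. Let $c_1$ be the given coefficient, and let $\calZ$ be the integral to be estimated. Fix small $\delta$ and $\eta$. Choose $b$ as in~\eqref{E:b}, with the additional property that $b=1$ on $[0,\max|df|^2]$. Then $\calZ=\calZ_{c_1}(g,m,f)$. For every large $L$, conditions~\eqref{E:b} hold, $f$ is $L$-contracting, and $c^*:=C_\delta L^2>c_1$.

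Put $c_j=(1+\tau/2)^{j-1}c_1$, and let $J$ be the first index with $c_J\geq c^*$. Apply Proposition~\ref{P:step} successively with $c=c_1,\dots,c_{J-1}$. Since $E(s)\geq s$, Lemma~\ref{L:large} applies to the final data and gives
\begin{multline*}
\log\Big((1-2\delta)^{n+1}(2ec^*)^{n/2}\,|\deg f|\vol(Y)\Big)\\
\leq\ \log\calZ+\sum_{j=1}^{J-1}\tau\Big(\frac{nc_j}{4(c_j-c_0)}+\frac{C\eta}{c_j}+\frac C{L^2}\Big).
\end{multline*}
We have $\tau c_j=2(c_{j+1}-c_j)$. So, as $\tau\to0$, the sum converges to a limit that is at most
\[
\frac n2\log\frac{c^*-c_0}{c_1-c_0}+C\eta+\frac{C}{L^2}\log\frac{C_\delta L^2}{c_1}.
\]
Here $C$ is independent of $L$, $\eta$ and $\delta$. Use $c^*-c_0\leq c^*$ to cancel $c^*$ from both sides. The theorem follows on letting first $L\to\infty$ and then $\eta,\delta\to0$.
\hfill$\square$

\subsection{Proof of Theorem~\ref{T:sharp}}
We may again assume that $\deg f\neq0$. Put $W=c|df|^2-\scal(g)$ and $a_n=4(n-1)/(n-2)$. For the metric $\tilde g=u^{4/(n-2)}g$, the corresponding function is
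\begin{equation}\label{E:conformal}
\widetilde W=u^{-\frac{n+2}{n-2}}\,(a_n\Delta u+Wu).
\end{equation}
If $u$ is a positive first eigenfunction of $-a_n\Delta-W$, then $\widetilde W$ is either everywhere nonpositive or everywhere positive. In the first case, Theorem~\ref{T:exp} fails for the metric $s\tilde g$ and its volume measure when $s$ is small. So $\widetilde W>0$.

Starting from this metric, consider the equation for a further conformal factor that makes~\eqref{E:conformal} equal to $n/2$. Small positive constants are subsolutions, and large constants are supersolutions. We can therefore choose $u>0$ with $\widetilde W\equiv n/2$. Let $\widetilde V=\vol(M,\tilde g)$. Theorem~\ref{T:exp} gives
\[
\widetilde V\ \geq\ \big(2(c-c_0)\big)^{n/2}\,|\deg f|\vol(Y).
\]
On the other hand, \eqref{E:conformal} and H\"older's inequality give
\[
\frac n2\widetilde V=\int_M\big(Wu^2-a_n|du|^2\big)\,dv_g\ \leq\ \Big(\int_MW_+^{n/2}\,dv_g\Big)^{2/n}\,\widetilde V^{1-2/n}.
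\]
Together these prove~\eqref{E:sharp}.

Suppose that equality holds. Then $u$ is constant, so $W$ is a positive constant. After rescaling we may assume that $W\equiv n(c-c_0)$. Equality then says that $\vol(M)=|\deg f|\vol(Y)$. The pair $(g,f)$ minimizes the left-hand side of~\eqref{E:sharp} among nearby pairs, so its first variation vanishes. Hence $f$ is harmonic and
\[
\Ric(g)=c\,f^*g_Y-(c-c_0)\,g.
\]
The Bochner formula of Eells and Sampson~\cite{ES} and~\eqref{E:Gauss} give
\[
\tfrac12\Delta|df|^2\ \geq\ (c-c_0)\,|df|^2\Big(\frac{|df|^2}{n}-1\Big).
\]
By the maximum principle, $|df|^2\leq n$. So the Jacobian of $f$ has absolute value at most $1$, with equality only where $df$ is an isometry. The volume identity forces equality everywhere. Thus $f$ is a Riemannian covering, and $\scal(g)=nc-W=nc_0$. The converse is immediate.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

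\bibitem{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{CLTZ} S.~Cecchini, S.~Lockman, T.~Tony and R.~Zeidler, \emph{Scalar curvature rigidity for compact symmetric spaces}, arXiv:2612.31341.

\bibitem{CS} S.~Cecchini and T.~Schick, \emph{Enlargeable metrics on nonspin manifolds}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem{ES} J.~Eells and J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

\bibitem{FIN} M.~Feldman, T.~Ilmanen and L.~Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. \textbf{15} (2005).

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GS} S.~Goette and U.~Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. \textbf{16} (2002).

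\bibitem{Gr} M.~Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{GL80} M.~Gromov and H.~B.~Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group.~I}, Ann. of Math. \textbf{111} (1980).

\bibitem{GL83} M.~Gromov and H.~B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem{Li} M.~Listing, \emph{Scalar curvature on compact symmetric spaces}, arXiv:1007.1832.

\bibitem{Ll} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998).

\bibitem{Ma} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{Mu} R.~M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem{OAIa} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, 2026, github.com/openai/math.

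\bibitem{OAIb} OpenAI, \emph{Spectral scalar curvature and uniform Urysohn width}, preprint, 2026, github.com/openai/math.

\bibitem{OAIc} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint, 2026, github.com/openai/math.

\bibitem{Pe} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SY79} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979).

\bibitem{SY81} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass theorem.~II}, Comm. Math. Phys. \textbf{79} (1981).

\bibitem{SY17} R.~Schoen and S.-T.~Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, arXiv:1704.05490.

\bibitem{Si} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{WWXZ} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

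\end{thebibliography}

\end{document}
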